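\documentclass[a4paper,12pt]{article}
\usepackage[margin=25truemm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{ithm}{Theorem}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{exm}[thm]{Example}

\newcommand{\BA}{\mathbb{A}}
\newcommand{\BC}{\mathbb{C}}
\newcommand{\BP}{\mathbb{P}}
\newcommand{\BQ}{\mathbb{Q}}
\newcommand{\BZ}{\mathbb{Z}}
\newcommand{\CE}{\mathcal{E}}
\newcommand{\CG}{\mathcal{G}}
\newcommand{\CI}{\mathcal{I}}
\newcommand{\CL}{\mathcal{L}}
\newcommand{\CO}{\mathcal{O}}
\newcommand{\Mb}{\overline{\mathcal{M}}}
\newcommand{\e}{\mathbf{e}}
\newcommand{\bj}{\mathbf{j}}
\newcommand{\vpi}{\varpi}
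\newcommand{\pg}{\overline{p}_{g}}
\newcommand{\pair}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Res}{Res}
\newenvironment{enu}{\begin{enumerate}[label=\textup{(\arabic*)}]}{\end{enumerate}}

\title{Finiteness, convergence, positivity and functoriality of the big quantum $K$-ring of flag manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We express all Schubert structure constants of the torus-equivariant big quantum $K$-ring of a flag manifold $G/P$ as logarithmic genera of explicit affine varieties. We deduce that this ring is positive, finite and functorial in $P$, and that its non-equivariant specialization converges.
\end{abstract}

\section{Introduction}

Fix a flag manifold $X=G/P$ of a simple complex algebraic group $G$, and a maximal torus $T\subset P$. Givental \cite{Giv2} and Lee \cite{Lee} assembled the genus zero $K$-theoretic Gromov--Witten invariants of $X$ into a family of commutative, associative products $\star_t$ on $K_T(X)$. The family depends on Novikov variables $Q_i$ and on a class $t=\sum_u t_u\CO^u$, where the $\CO^u$ are the Schubert classes. It is called the \emph{big quantum $K$-ring}, and its member at $t=0$ is the \emph{small} quantum $K$-ring.

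Quantum Schubert calculus asks for the structure constants $c_{u_1,\ldots,u_n}^{w,d}\in R(T)$ in the expansion
\begin{equation}\label{eq:constants}
\CO^{u_1}\star_t\CO^{u_2}=\sum_{n\ge2}\frac{1}{(n-2)!}\sum_{u_3,\ldots,u_n,\,w,\,d}c_{u_1,\ldots,u_n}^{w,d}\;t_{u_3}\cdots t_{u_n}\,Q^d\,\CO^w .
\end{equation}
Each of them is an alternating sum of products of Euler characteristics. Unlike in quantum cohomology, no dimension constraint bounds the degree $d$.

Almost everything known concerns the small ring, that is, the terms with $n=2$. It has Borel-type presentations, due to Maeno--Naito--Sagaki \cite{MNS} in type $A$ and to Kouno--Naito \cite{KN} in type $C$. Its products are polynomial in $Q$, by Buch--Chaput--Mihalcea--Perrin \cite{BCMP1} for cominuscule $X$, and by Anderson--Chen--Tseng \cite{ACT} and Kato \cite{Kat1,Kat2} in general. Kato \cite{Kat2} also showed that it is functorial in $P$. Its structure constants were conjectured to alternate in sign \cite{LM,BM,BCMP2}; this was proved non-equivariantly for minuscule $X$ in \cite{BCMP3}, and the general case is listed as open in \cite{FGLX}.

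For the big ring, Iritani--Milanov--Tonita \cite{IMT} found a reconstruction procedure, and used it to prove convergence for projective spaces and for $Fl_3$. Convergence and semisimplicity of the big quantum \emph{cohomology} of $G/P$ are the subject of recent work of Li--Liu--Yu--Zhang \cite{LLYZ}. We know of no finiteness, positivity or functoriality theorem for the big quantum $K$-ring of a general flag manifold.

In this paper, we prove such theorems for every $G$ and $P$. They all start from one formula, which says what the constants in \eqref{eq:constants} count. Put
\begin{equation}\label{eq:delta}
\delta:=\ell(w)+\int_d c_1(T_X)+n-2-\sum_{k=1}^n\ell(u_k).
\end{equation}

\begin{ithm}[= Theorem~\ref{thm:genus}]
There are explicit affine varieties $Y_{\bj}$ of polynomial curves in $X$ such that
\[
(-1)^{\delta}c_{u_1,\ldots,u_n}^{w,d}=\sum_{\bj}\pg(Y_{\bj})\prod_{i}(\e^{-\alpha_i}-1)^{j_i},
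\]
where $\pg$ is the logarithmic geometric genus, the $\alpha_i$ are the simple roots, and the sum is finite.
\end{ithm}

\begin{ithm}[= Theorems~\ref{thm:ring} and~\ref{thm:invariants}]
The big quantum $K$-ring of $G/P$ has the following properties.
\begin{enu}
\item \emph{Positivity.} $(-1)^\delta c_{u_1,\ldots,u_n}^{w,d}$ is a polynomial in the $\e^{-\alpha_i}-1$ with nonnegative integer coefficients.
\item \emph{Finiteness.} $c_{u_1,\ldots,u_n}^{w,d}=0$ unless $d_i\le nb_i$ for all $i$, where the $b_i$ are read off from the inverse Cartan matrix.
\item \emph{Convergence.} Non-equivariantly, \eqref{eq:constants} converges near $t=0$ for every complex value of $Q$.
\item \emph{Rationality.} For every $n$, the generating series of the $n$-point invariants is a polynomial in $Q$ divided by $\prod_i(1-Q_i)$.
\item \emph{Functoriality.} For $P\subset P'$, pushing forward along $G/P\to G/P'$ and setting the superfluous $Q_i$ equal to $1$ is a homomorphism of big quantum $K$-rings.
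\end{enu}
\end{ithm}

If we set $t=0$, then (1) is the sign conjecture above, and (2) and (5) recover the theorems of \cite{ACT,Kat1,Kat2} just quoted, without semi-infinite flag manifolds. We do not obtain a combinatorial rule for the genera $\pg(Y_\bj)$.

The proof runs as follows. First we write a structure constant as the Euler characteristic of the ideal sheaf of a boundary divisor on a space of stable maps; for $n=2$ this goes back to \cite{Giv2,BM}. Givental's contraction \cite{Giv1} maps the complement of the boundary properly and birationally onto an affine variety. So the Kawamata--Viehweg theorem applies, as in Brion's proof \cite{Br1} of positivity in ordinary $K$-theory, and we treat the equivariant parameters by the method of Anderson--Griffeth--Miller \cite{AGM}. Finiteness holds because the affine variety is covered by lines when $d$ is large; the inequality that appears is an $n$-point, $K$-theoretic relative of one of Leung--Li \cite{LL}. Convergence comes from adjunction and B\'ezout's theorem. Finally, finiteness allows us to let some of the $d_i$ tend to infinity, and this gives functoriality.

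Section~\ref{sec:setting} contains the notation, and Section~\ref{sec:main} the statements. Section~\ref{sec:tools} collects facts on stable maps and logarithmic genera. We prove the genus formula in Section~\ref{sec:key}, properties (1)--(3) in Section~\ref{sec:ring}, and properties (4) and (5) in Section~\ref{sec:functor}. Two lemmas are proved in the appendices.

\section{Basic setting}\label{sec:setting}

\subsection{Notation for root systems and flag manifolds}

We take $G$ to be simply connected, with opposite Borel subgroups $B,B^-\supset T$, and write $N$ for the unipotent radical of $B$. The simple roots and fundamental weights are $\alpha_i$ and $\vpi_i$, $i\in I$, and $x_\alpha$ is the root subgroup of a root $\alpha$. A weight $\lambda$ gives a character $\e^\lambda\in R(T)$ and a line bundle $\CO(\lambda)=G\times_B\BC_{-\lambda}$.

Let $P\supset B$ be the parabolic subgroup of a subset $I_P\subset I$, and put $I^P:=I\setminus I_P$ and $X:=G/P$. A \emph{degree} is a tuple $d=(d_i)_{i\in I^P}$ of nonnegative integers, regarded as the curve class on which $\CO(\vpi_i)$ has degree $d_i$. We put $|d|:=\sum_i d_i$ and $Q^d:=\prod_iQ_i^{d_i}$. For $i\in I^P$, write $\vpi_i=\sum_{j\in I}a_{ij}\alpha_j$. The $a_{ij}$ are nonnegative, and we set
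\[
b_i:=\sum_{j\in I^P}a_{ij}.
\]
For example, $b_i=k(m-k)/m$ for the Grassmannian of $k$-planes in $\BC^m$.

For a minimal coset representative $w\in W^P$, the Schubert varieties $X_w=\overline{BwP/P}$ and $X^w=\overline{B^-wP/P}$ have dimension and codimension $\ell(w)$, respectively. Let $\partial X_w$ be the complement of the open cell in $X_w$. The classes $\CO^w:=[\CO_{X^w}]$ and $\CI_w:=[\CO_{X_w}(-\partial X_w)]$ are dual bases of $K_T(X)$ for the pairing $\chi(\sigma\cdot\tau)$.

We fix Bott--Samelson resolutions $Z_w\to X_w$ and $Z^w\to X^w$. They are equivariant for $B$ and $B^-$, respectively, and are isomorphisms over the open cells, whose complements $\partial Z_w$ and $\partial Z^w$ are simple normal crossing divisors. The classes $[\CO_{Z^w}]$ and $[\CO_{Z_w}(-\partial Z_w)]$ push forward to $\CO^w$ and $\CI_w$. See \cite{Br2,AGM} for these facts.

\subsection{The big quantum $K$-ring}

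The stack $\Mb_{0,n}(X,d)$ of stable maps is a smooth proper Deligne--Mumford stack of dimension $\dim X+\int_dc_1(T_X)+n-3$, and its boundary has normal crossings \cite{FP}. Its coarse space is projective, irreducible and rational \cite{FP,KP}. Each evaluation map $\ev_k$ is $G$-equivariant, hence smooth, and so is its restriction to any boundary stratum. For $\sigma_1,\ldots,\sigma_n\in K_T(X)$, put
\[
\langle\sigma_1,\ldots,\sigma_n\rangle_d:=\chi\Bigl(\Mb_{0,n}(X,d),\prod_k\ev_k^*\sigma_k\Bigr),\qquad
\CG(\sigma_1,\ldots,\sigma_n):=\sum_d\langle\sigma_1,\ldots,\sigma_n\rangle_d\,Q^d .
\]
For $d=0$ and $n=1,2$, we define the invariant to be $\chi(\prod_k\sigma_k)$. With this convention, inserting the class $1$ does not change an invariant with $n\ge1$ \cite{Giv2,Lee}.

Let $t_u$, $u\in W^P$, be formal variables, and $t:=\sum_ut_u\CO^u$. We extend $\CG$ linearly over $(R(T)\otimes\BQ)[\![Q,t]\!]$, and put
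\[
\CG_t(\sigma_1,\ldots,\sigma_n):=\sum_{m\ge0}\frac1{m!}\,\CG(\sigma_1,\ldots,\sigma_n,\underbrace{t,\ldots,t}_m).
\]
The pairing $\CG_t(\sigma,\tau)$ is nondegenerate, and the big quantum product is defined by
\begin{equation}\label{eq:product}
\CG_t(\sigma\star_t\tau,\upsilon)=\CG_t(\sigma,\tau,\upsilon)\qquad\text{for all }\upsilon\in K_T(X).
\end{equation}
The structure constants are defined by \eqref{eq:constants}, and are taken to be symmetric in $u_3,\ldots,u_n$.

\section{Structure constants of the big quantum $K$-ring}\label{sec:main}

\begin{defn}
Let $Y$ be an irreducible quasi-projective variety. Choose a smooth projective variety $\widetilde Y$, a simple normal crossing divisor $\Delta$ on it, and a proper birational morphism $\widetilde Y\setminus\Delta\to Y$. The \emph{logarithmic genus} of $Y$ is
\[
\pg(Y):=\dim H^0(\widetilde Y,\omega_{\widetilde Y}(\Delta)).
\]
It does not depend on the choices \cite[Chapter~11]{Iit}. For reducible $Y$ we sum over the irreducible components, and $\pg(\emptyset):=0$.
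\end{defn}

Fix $n\ge2$, elements $u_1,\ldots,u_n,w\in W^P$ and a degree $d$, and put $r:=|d|$. Let $E$ be the irreducible $G$-module of highest weight $\lambda:=\sum_{i\in I^P}\vpi_i$, so that $X\subset\BP(E)$. A morphism $\BP^1\to X$ of degree $d$ is given, up to a scalar, by a nowhere vanishing polynomial
\[
f=f_0+f_1z+\cdots+f_rz^r\in E[z]_{\le r},\qquad f_r\ne0,
\]
and its value at $\infty$ is $[f_r]$. Let $p_w\in E^*$ be the coordinate of the extremal weight $w\lambda$. Its zero set on $X_w$ is $\partial X_w$.

For $\bj=(j_i)\in\BZ_{\ge0}^I$, put $\BA^{\bj}:=\prod_i\BA^{j_i}$ and $|\bj|:=\sum_ij_i$. Let $\Gamma_\bj$ be the set of maps $\gamma:\BA^\bj\to N$ of the form $\gamma(y)=\prod_{\alpha>0}x_\alpha(\gamma_\alpha(y))$, where, for $\alpha=\sum_im_i\alpha_i$, the polynomial $\gamma_\alpha$ has degree at most $m_i$ in the coordinates of $\BA^{j_i}$. In particular, $\Gamma_0=N$.

\begin{defn}\label{def:Y}
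Choose general $\gamma_1,\ldots,\gamma_n\in\Gamma_\bj$, and put $x_1:=0$, $x_2:=1$. In the affine space
\[
\BA^\bj\times\{f\in E[z]_{\le r}\mid p_w(f_r)=1\}\times\BA^{n-2},
\]
let $Y_\bj^\circ$ be the set of points $(y,f,x_3,\ldots,x_n)$ such that $x_1,\ldots,x_n$ are distinct, $f$ vanishes nowhere and defines a morphism $\BP^1\to X$ of degree $d$, and
\[
[f_r]\in X_w,\qquad [f(x_k)]\in\gamma_k(y)X^{u_k}\quad(1\le k\le n).
\]
We define $Y_\bj$ to be the closure of $Y_\bj^\circ$ in this affine space.
\end{defn}

Our main results are the following three theorems; $\delta$ is given by \eqref{eq:delta}.

\begin{thm}\label{thm:genus}
The variety $Y_\bj$ is empty or of pure dimension $\delta+|\bj|$. Only finitely many of the $\pg(Y_\bj)$ are nonzero, and
\begin{equation}\label{eq:genus}
(-1)^{\delta}c_{u_1,\ldots,u_n}^{w,d}=\sum_{\bj\in\BZ_{\ge0}^I}\pg(Y_{\bj})\prod_{i\in I}(\e^{-\alpha_i}-1)^{j_i}.
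\end{equation}
In particular, the non-equivariant structure constant is $(-1)^\delta\pg(Y_0)$.
\end{thm}

\begin{exm}
Let $X=\BP^1$, $d=1$, and let all $u_k$ be the reflection $s$, so that the $\gamma_kX^s$ are general points $a_k$. If $w$ is the identity, then $Y_0$ is a point. If $w=s$, then the value at $\infty$ identifies $Y_0$ with $\BA^1\setminus\{a_3,\ldots,a_n\}$, whose logarithmic genus is $n-2$. Hence, non-equivariantly and for $t=t_s\CO^s$,
\[
\CO^s\star_t\CO^s=Q\exp(t_s)\,(1-t_s\CO^s)+O(Q^2).
\]
\end{exm}

\begin{thm}\label{thm:ring}
\begin{enu}
\item We have $(-1)^\delta c_{u_1,\ldots,u_n}^{w,d}\in\BZ_{\ge0}[\e^{-\alpha_i}-1\mid i\in I]$.
\item If $d_i>nb_i$ for some $i\in I^P$, then $c_{u_1,\ldots,u_n}^{w,d}=0$. So every Taylor coefficient of $\star_t$ in $t$ is a polynomial in $Q$.
\item There is a constant $C$, depending only on $X$, such that the non-equivariant structure constants satisfy $|c_{u_1,\ldots,u_n}^{w,d}|\le C^{n+|d|}\,n!$. For some $\epsilon>0$, the non-equivariant product converges absolutely for all $(Q,t)$ with $\sum_u|t_u|<\epsilon\prod_i(1+|Q_i|)^{-b_i}$.
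\end{enu}
\end{thm}

The bound in (2) is attained for the Grassmannian of $k$-planes in $\BC^{2k}$ with $n=2$, since $Q^k$ occurs in the square of the class of a point.

\begin{thm}\label{thm:invariants}
Let $n\ge1$ and $\sigma_1,\ldots,\sigma_n\in K_T(X)$.
\begin{enu}
\item The series $\prod_{i\in I^P}(1-Q_i)\cdot\CG(\sigma_1,\ldots,\sigma_n)$ is a polynomial, of degree at most $2(n-1)b_i$ in $Q_i$.
\item If $d_i\ge2(n-1)b_i$ for all $i$, then $\langle\sigma_1,\ldots,\sigma_n\rangle_d=\prod_k\chi(\sigma_k)$.
\item Let $P\subset P'$, and let $\pi:G/P\to G/P'$ be the projection. Extend $\pi_*$ by $Q_i\mapsto1$ for $i\in I_{P'}\setminus I_P$, fixing the other variables. Then, for $\sigma,\tau\in K_T(G/P)$,
\[
\pi_*(\sigma\star_t\tau)=\pi_*\sigma\star_{\pi_*t}\pi_*\tau .
\]
\end{enu}
\end{thm}

\section{Stable maps and logarithmic genera}\label{sec:tools}

\subsection{A boundary divisor}

Let $M:=\Mb_{0,n+1}(X,d)$, with marked points $z_1,\ldots,z_n,z_\infty$. Let $D\subset M$ be the reduced divisor of stable maps having a node that separates $z_\infty$ from both $z_1$ and $z_2$.

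\begin{prop}\label{prop:boundary}
The divisor $D$ has simple normal crossings, and
\[
c_{u_1,\ldots,u_n}^{w,d}=\chi\Bigl(M,\ [\CO_M(-D)]\cdot\ev_\infty^*\CI_w\cdot\prod_{k=1}^n\ev_k^*\CO^{u_k}\Bigr).
\]
\end{prop}

\begin{proof}
To a separating node, attach the pair $(A,d')$, where $A\subset\{3,\ldots,n\}$ lists the other marked points on the side of $z_\infty$ and $d'$ is the degree of that side. The separating nodes of a stable map lie along a chain. By stability, their pairs are distinct and different from $(\emptyset,0)$. So $D$ is a union of smooth divisors $D_{A,d'}$ meeting transversally, and
\begin{equation}\label{eq:incl}
[\CO_M(-D)]=\prod_{(A,d')}\bigl(1-[\CO_{D_{A,d'}}]\bigr).
\end{equation}
A nonempty intersection of $h$ of these divisors is an iterated fiber product over $X$ of $h+1$ spaces of stable maps. The first factor carries $z_1$ and $z_2$, and the last carries $z_\infty$.

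Define a product $\circ$ and an operator $H$ by
\[
\chi((\sigma\circ\tau)\cdot\upsilon)=\CG_t(\sigma,\tau,\upsilon),\qquad
\chi(H\sigma\cdot\upsilon)=\CG_t(\sigma,\upsilon)-\chi(\sigma\cdot\upsilon).
\]
Then \eqref{eq:product} says that $\sigma\star_t\tau=\sum_{h\ge0}(-H)^h(\sigma\circ\tau)$. The evaluation maps are smooth, and the diagonal of $X$ has class $\sum_v\CO^v\boxtimes\CI_v$. Hence the Taylor coefficients of $\chi(H^h(\CO^{u_1}\circ\CO^{u_2})\cdot\CI_w)$ are the sums of the Euler characteristics of $\ev_\infty^*\CI_w\prod_k\ev_k^*\CO^{u_k}$ over the $h$-fold intersections. Comparing with \eqref{eq:incl} proves the proposition.
\end{proof}

\begin{lem}\label{lem:contraction}
There is a $G$-equivariant morphism
\[
\theta=([f],x_3,\ldots,x_n):M\to\BP(E[z]_{\le r})\times(\BP^1)^{n-2}
\]
with the following properties.
\begin{enu}
\item If the domain is smooth, and is identified with $\BP^1$ by $(z_1,z_2,z_\infty)=(0,1,\infty)$, then $f$ is the polynomial of the map and $x_k=z_k$.
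\item A point lies outside $D$ if and only if $f_r\ne0$ and all $x_k\neq\infty$. In that case $\ev_\infty=[f_r]$.
\end{enu}
\end{lem}

\begin{proof}
Stabilizing the domain with respect to $z_1,z_2,z_\infty$ alone gives, in families, a map to $(\BP^1;0,1,\infty)$. It is an isomorphism on one component $C_0$ and contracts the others. Let $x_k$ be the image of $z_k$.

We now have a stable map to $\BP(E)\times\BP^1$ of degree $(r,1)$. Givental's Main Lemma \cite{Giv1} provides a morphism from the space of such maps to $\BP(E[z]_{\le r})$. Viewing $E[z]_{\le r}$ as $E$-valued binary forms of degree $r$, its value is the form of the restriction to $C_0$, multiplied by a scalar form that vanishes at each node of $C_0$ to an order equal to the degree of the tree attached there. This defines $\theta$, and (1) is clear.

A point lies in $D$ exactly when a tree is attached to $C_0$ at $\infty$. By stability, such a tree has positive degree or carries some $z_k$ with $3\le k\le n$. This gives (2).
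\end{proof}

\subsection{Three lemmas on logarithmic genera}

\begin{lem}\label{lem:vanishing}
Let $V$ be a connected smooth proper Deligne--Mumford stack of dimension $m$, with trivial generic stabilizer and projective coarse space, and let $\Delta$ be a simple normal crossing divisor on $V$. Let $\varphi:V\to\Sigma$ be a morphism to a projective variety that is birational onto its image. Suppose that $\Delta$ is the set-theoretic preimage of an effective ample divisor $H$. Then
\[
\chi(V,\CO_V(-\Delta))=(-1)^m\,\pg(\varphi(V)\setminus H).
\]
\end{lem}

\begin{proof}
Let $V'$ be the coarse space and $\Delta'$ the reduced image of $\Delta$. Then $V'$ is $\BQ$-factorial, and $\CO_V(-\Delta)$ has the same cohomology as $\CO_{V'}(-\Delta')$. The pullback $A$ of $H$ to $V'$ is nef, big and effective, with support $\Delta'$.

Locally, $(V',\Delta')$ is a finite quotient of a simple normal crossing pair. So it is log canonical, and $(V',\Delta'-\epsilon A)$ is klt for small rational $\epsilon>0$ \cite[Proposition~5.20]{KM}. We apply the Kawamata--Viehweg theorem in the following form \cite[Theorem~2.70]{KM}: if $(V',\Theta)$ is a proper klt pair and $F$ is a $\BQ$-Cartier Weil divisor with $F-\Theta$ nef and big, then $H^i(V',\CO(-F))=0$ for $i<m$. With $F=\Delta'$ and $\Theta=\Delta'-\epsilon A$, duality in top degree gives
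\[
\chi(V,\CO_V(-\Delta))=(-1)^m\dim H^0(V',\CO(K_{V'}+\Delta')).
\]

Take a log resolution $\widetilde V\to V'$, and let $\widetilde\Delta$ be the reduced preimage of $\Delta'$. The discrepancies of $(V',\Delta')$ are at least $-1$, and are greater than $-1$ outside $\widetilde\Delta$. Therefore $H^0(V',\CO(K_{V'}+\Delta'))=H^0(\widetilde V,\omega_{\widetilde V}(\widetilde\Delta))$. Since $\widetilde V\setminus\widetilde\Delta\to\varphi(V)\setminus H$ is proper and birational, the lemma follows.
\end{proof}

\begin{lem}\label{lem:lines}
Let $Y$ be an irreducible closed subvariety of an affine space. If a general point of $Y$ lies on an affine line contained in $Y$, then $\pg(Y)=0$.
\end{lem}

\begin{proof}
The lines in $Y$ form a family of finite type. So there is a dominant, generically finite morphism $\BA^1\times S\to Y$ with $S$ smooth. The induced rational map to $\widetilde Y\setminus\Delta$ is defined in codimension one, by properness, and hence everywhere after shrinking $S$. Pullback is injective on logarithmic forms of top degree, so $\pg(Y)\le\pg(\BA^1\times S)$. The latter is zero, because $\omega_{\BP^1}(\infty)$ has no sections.
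\end{proof}

The third lemma is proved in Appendix~\ref{app:bound}.

\begin{lem}\label{lem:bound}
Let $\Sigma$ be a smooth projective variety of dimension $s$ with $\omega_\Sigma^{-1}$ globally generated. Let $L$ be a very ample line bundle, $H\in|L|$, and $Z$ the zero scheme of a set of sections of $L^{a}$, $a\ge1$. If $Y$ is a union of irreducible components of $Z\setminus H$ along which $Z$ is generically reduced, then
\[
\pg(Y)\le2^{as+1}a^s\,(L^s).
\]
\end{lem}

\section{The key formula}\label{sec:key}

In this section we prove Theorem~\ref{thm:genus}. Write $c:=c_{u_1,\ldots,u_n}^{w,d}$. The center of $G$ acts trivially on all spaces and sheaves in Proposition~\ref{prop:boundary}, so $c$ is a Laurent polynomial in the $\e^{\alpha_i}$. Let $c_\bj$ be the coefficient of $\prod_i(1-\e^{-\alpha_i})^{j_i}$ in its Taylor expansion at the identity of $T$.

\subsection{Extracting a coefficient}

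Fix $\bj$, and put $S:=\prod_i\BP^{j_i}$ and $\partial S:=S\setminus\BA^\bj$. Consider the principal bundle on $S$ for the adjoint torus such that $\alpha_i$ corresponds to $\CO(1)$ on the $i$-th factor. We trivialize it over $\BA^\bj$ in the standard way. For a space or class $Z$ with an action of this torus, $Z_S$ denotes the associated bundle or class over $S$.

The element $1-\e^{-\alpha_i}$ maps to the class of a hyperplane in $\BP^{j_i}$, and $\chi(\BP^j,\CO_{\BP^{j-h}}(-1))=\delta_{h,j}$. Hence $c_\bj=\chi(S,c_S\cdot[\CO_S(-\partial S)])$.

Let $M_w:=M\times_XZ_w$, formed with $\ev_\infty$. It is smooth, and the preimages of $D$, $\partial Z_w$ and $\partial S$ form a simple normal crossing divisor $\Delta$ on $(M_w)_S$. By Proposition~\ref{prop:boundary} and the projection formula,
\begin{equation}\label{eq:cj}
c_\bj=\chi\Bigl((M_w)_S,\ [\CO(-\Delta)]\cdot\prod_{k=1}^n\ev_k^*(\CO^{u_k})_S\Bigr).
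\end{equation}

\subsection{Transversality}

As a scheme, the group scheme $N_S$ is the total space of a direct sum of line bundles, one for each positive root. These are globally generated, and the group of global sections of $N_S$ is $\Gamma:=\Gamma_\bj$. So $\Gamma$ is a connected unipotent group acting on $X_S$, and $\Gamma\times S\to N_S$ is smooth.

The action map $N\times Z^u\to X$ is smooth, because $N\times Z^u$ is open in $G\times_{B^-}Z^u$, which is smooth over $X$ by homogeneity. Therefore $\Gamma\times(Z^u)_S\to X_S$ is smooth. The same holds for each component of $\partial Z^u$ in place of $Z^u$.

For $\gamma=(\gamma_1,\ldots,\gamma_n)\in\Gamma^n$, let $V$ be the stack of tuples $(\mu,\zeta_1,\ldots,\zeta_n)$, with $\mu\in(M_w)_S$ and $\zeta_k\in(Z^{u_k})_S$, such that $\ev_k(\mu)$ is the translate by $\gamma_k$ of the image of $\zeta_k$ in $X_S$. By the previous paragraph, the total space of this family over $\Gamma^n$ is smooth over $(M_w)_S$. Generic smoothness gives the following for general $\gamma$.
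\begin{enumerate}[label=(\alph*)]
\item $V$ is empty or smooth of pure dimension $\dim(M_w)_S-\sum_k\ell(u_k)=\delta+|\bj|$.
\item The preimage $\Delta_V$ of $\Delta$ is a simple normal crossing divisor.
\item The open substack $V^\circ\subset V\setminus\Delta_V$ on which the domain curve is smooth and every $\zeta_k$ lies in the open cell is dense.
\end{enumerate}
By (a), the fiber product defining $V$ is Tor-independent. Since $\Gamma$ acts trivially on $K(X_S)$, equation \eqref{eq:cj} becomes
\begin{equation}\label{eq:cV}
c_\bj=\chi(V,\CO_V(-\Delta_V)).
\end{equation}

\subsection{Finishing the proof of Theorem~\ref{thm:genus}}

Lemma~\ref{lem:contraction} gives a morphism
\[
\varphi:V\to\Sigma:=\BP(E[z]_{\le r})_S\times(\BP^1)^{n-2}.
\]
The hyperplane $p_w(f_r)=0$ is $T$-stable, so it defines a divisor $H_0$ on $\BP(E[z]_{\le r})_S$ that is ample relative to $S$. For large $a$, the effective divisor
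\[
H:=H_0+\sum_{k=3}^n\{x_k=\infty\}+a\,\partial S
\]
is ample on $\Sigma$. Its complement is the affine space of Definition~\ref{def:Y}. By Lemma~\ref{lem:contraction}\,(2), and because $p_w$ cuts out $\partial X_w$, the preimage of $H$ is $\Delta_V$ as a set.

Points of $V^\circ$ have no automorphisms, and $\varphi$ is injective on $V^\circ$ by Lemma~\ref{lem:contraction}\,(1). Also,
\[
\varphi(V^\circ)\subset Y_\bj^\circ\subset\varphi(V\setminus\Delta_V),
\]
and the last set is closed in $\Sigma\setminus H$. By (c), it equals $Y_\bj$, and $\varphi$ maps the connected components of $V\setminus\Delta_V$ birationally onto the distinct irreducible components of $Y_\bj$. This proves the statement on dimensions. Applying Lemma~\ref{lem:vanishing} to each component of $V$, we obtain from \eqref{eq:cV}
\[
c_\bj=(-1)^{\delta+|\bj|}\,\pg(Y_\bj).
\]
This is \eqref{eq:genus}, as an identity of power series in the variables $\eta_i:=\e^{-\alpha_i}-1$.

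It remains to see that the series is finite. It has nonnegative coefficients, and it represents a Laurent polynomial in the $1+\eta_i$. Its restriction to the diagonal $\eta_i=\eta$ has no singularity for $\eta>0$, so it converges for all $\eta$ by Pringsheim's theorem. Hence the series converges absolutely on $\BC^I$. The Laurent polynomial thus has no poles, and is a polynomial. This completes the proof of Theorem~\ref{thm:genus}, and also proves Theorem~\ref{thm:ring}\,(1). \qed

\section{Finiteness and convergence}\label{sec:ring}

\subsection{Proof of Theorem~\ref{thm:ring}\,(2)}

Assume that $d_i>nb_i$ for some $i\in I^P$. By Theorem~\ref{thm:genus} and Lemma~\ref{lem:lines}, it suffices to show that every point $(y,f,x)$ of $Y_\bj^\circ$ lies on an affine line contained in $Y_\bj$.

The lifts of $f:\BP^1\to G/P$ to $G/B$ are the Borel reductions of the induced bundle for the Levi quotient of $P$. By Grothendieck's theorem, this bundle reduces to $T$. Twisting such a reduction by an element of the Weyl group of $P$, we obtain a lift $\widetilde f$ whose degree $\widetilde d$ satisfies $\pair{\alpha_j}{\widetilde d}\le0$ for all $j\in I_P$. Here $\pair{\nu}{\widetilde d}$ denotes the degree of $\widetilde f^*\CO(\nu)$. Since
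\[
nb_i<d_i=\sum_{j\in I}a_{ij}\pair{\alpha_j}{\widetilde d},
\]
there is $j\in I^P$ with $m:=\pair{\alpha_j}{\widetilde d}\ge n+1$.

The weight spaces of $E$ of weights $\lambda$ and $\lambda-\alpha_j$ span a $B$-stable plane, whose projectivization is a line in $X$. Via $\widetilde f$, this plane gives a subbundle $\CE\subset E\otimes\CO_{\BP^1}$ of rank two, all of whose projectivized fibers lie in $X$. It contains the line subbundle $\CL\simeq\CO(-r)$ spanned by $f$, and $\CL^{-1}\otimes(\CE/\CL)\simeq\widetilde f^*\CO(\alpha_j)$ has degree $m$. By Riemann--Roch,
\[
\dim\Hom(\CL,\CE)\ge m+2>n+2.
\]
So there is a nonzero $g\in\Hom(\CL,\CE)\subset E[z]_{\le r}$ that vanishes at $\infty$ (two conditions) and takes values in $\CL$ at $x_1,\ldots,x_n$ ($n$ conditions).

For $s\in\BC$, the polynomial $f+sg$ has leading coefficient $f_r$. For all $s$ in a Zariski neighborhood of $0$ it vanishes nowhere. It then defines a morphism to $X$ of degree $d$, with the same values as $f$ at $x_1,\ldots,x_n$. Hence the line $\{(y,f+sg,x)\mid s\in\BC\}$ lies in $Y_\bj$, as required. \qed

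\subsection{Proof of Theorem~\ref{thm:ring}\,(3)}

We estimate $\pg(Y_0)$. Put $r':=\max(r,1)$, and take
\[
\Sigma:=\BP(E[z]_{\le r})\times\BP^{n-2},\qquad L:=\CO(1,r').
\]
The complement of the affine space containing $Y_0$ is the support of a divisor $H\in|L|$. We have
\[
s:=\dim\Sigma\le(r+1)\dim E+n,\qquad (L^s)=\binom{s}{n-2}(r')^{n-2}\le2^s\,n!\exp(r').
\]

Choose $a$, depending only on $X$, such that the ideal sheaves in $\BP(E)$ of $X$ and of all $X^u$ and $X_w$ are generated by forms of degree $a$. Consider the following equations:
\begin{itemize}
\item the coefficients of $h(f(z))$, for the forms $h$ of $X$;
\item $h(f(x_k))$, for the forms $h$ of $\gamma_kX^{u_k}$, where $1\le k\le n$;
\item $h(f_r)$, for the forms $h$ of $X_w$.
\end{itemize}
They are homogeneous of degree $a$ in $f$, and have total degree at most $ar'$ in the $x_k$. So they extend to sections of $L^a$; let $Z$ be their zero scheme.

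The set $Y_0^\circ$ is open in $Z$, because the degree $d$ is locally constant where $f$ vanishes nowhere. Near a point of $\varphi(V^\circ)$, the scheme $Z$ represents the same functor as $V^\circ$, which is smooth. Thus Lemma~\ref{lem:bound} applies, and gives
\[
\pg(Y_0)\le2^{as+1}a^s\,2^s\,n!\exp(r')\le C^{n+|d|}\,n!
\]
for a constant $C$ depending only on $X$.

By part (2), only the degrees with $d_i\le nb_i$ contribute to \eqref{eq:constants}. So the sum of the absolute values of the terms with a given $n$ is at most
\[
C_1^n\,\prod_i(1+|Q_i|)^{nb_i}\,\Bigl(\sum_u|t_u|\Bigr)^{n-2}
\]
for another constant $C_1$. This proves the convergence, with $\epsilon=1/C_1$. \qed

\begin{cor}
Generic semisimplicity of the big quantum cohomology of $X$ (for which see \cite{LLYZ}) implies generic semisimplicity of its non-equivariant big quantum $K$-ring.
\end{cor}

\begin{proof}
By Theorem~\ref{thm:genus}, the non-equivariant constants vanish for $\delta<0$. For $\delta=0$ they count the points of $Y_0$, so they are the cohomological Gromov--Witten invariants. Multiplying each constant by $\hbar^\delta$ amounts to rescaling the basis and the variables $Q_i,t_u$ by powers of $\hbar$. At $\hbar=0$ we obtain big quantum cohomology. If the discriminant of the trace form is nonzero there, then it is nonzero before rescaling.
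\end{proof}

\section{Gromov--Witten invariants and functoriality}\label{sec:functor}

We use the following consequence of a theorem of Koll\'ar; see \cite[Theorem~3.1]{BM} and \cite[Proposition~5.2]{BCMP1}.
\begin{itemize}
\item[$(*)$] If a surjective $T$-equivariant morphism of irreducible projective varieties with rational singularities has rationally connected general fiber, then it pushes the class of the structure sheaf forward to the class of the structure sheaf.
\end{itemize}
We apply it to coarse spaces of stable maps. These have quotient singularities, and they give the same invariants as the stacks.

\subsection{Proof of Theorem~\ref{thm:invariants}\,(1)}

The map $\ev_1:\Mb_{0,3}(X,d)\to X$ is a trivial fibration over the open cell, and its source is rational. So its fibers are irreducible and unirational, and $(*)$ gives
\[
\CG(\sigma)=\CG(\sigma,1,1)=\chi(\sigma)\prod_{i\in I^P}(1-Q_i)^{-1}.
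\]
This is the case $n=1$.

For $n\ge2$, let $\Phi(\sigma_1,\ldots,\sigma_n)$ be the $R(T)$-multilinear map with
\[
\Phi(\CO^{u_1},\ldots,\CO^{u_n})=\sum_{w,d}c_{u_1,\ldots,u_n}^{w,d}\,Q^d\,\CO^w.
\]
Taking $\upsilon=1$ in \eqref{eq:product} gives $\CG_t(\sigma,\tau)=\CG_t(\sigma\star_t\tau)$. Comparing Taylor coefficients, we find
\[
\CG(\sigma_1,\ldots,\sigma_n)=\sum_{A\sqcup A'=\{3,\ldots,n\}}\CG\bigl(\Phi(\sigma_1,\sigma_2,\sigma_A),\sigma_{A'}\bigr),
\]
where $\sigma_A$ stands for the list $(\sigma_k)_{k\in A}$. By Theorem~\ref{thm:ring}\,(2) and induction on $n$, each summand becomes a polynomial after multiplication by $\prod_i(1-Q_i)$. Its degree in $Q_i$ is at most $(|A|+2)b_i+2|A'|b_i\le2(n-1)b_i$. \qed

\medskip
In particular, $\langle\sigma_1,\ldots,\sigma_n\rangle_d$ is independent of $d_i$ in the range $d_i\ge2(n-1)b_i$. So the limit as some of the $d_i$ tend to infinity exists, and may be taken in any order.

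\subsection{Passing to the limit}

Let $\pi:G/B\to X=G/P$ be the projection. We say that a degree $\widetilde d$ of $G/B$ \emph{lies over} a degree $d$ of $X$ if $\widetilde d_i=d_i$ for all $i\in I^P$. The next lemma is proved in Appendix~\ref{app:lifts}.

\begin{lem}\label{lem:lifts}
Fix $n\ge3$ and $d$, and let $\widetilde d$ lie over $d$, with $\widetilde d_j$ sufficiently large for all $j\in I_P$. The following morphisms are surjective, with rationally connected general fiber:
\begin{enu}
\item $\Mb_{0,n}(G/B,\widetilde d)\to\Mb_{0,n}(X,d)\times_{X^n}(G/B)^n$, if $|I_P|=1$;
\item $\Mb_{0,n}(G/B,\widetilde d)\to\Mb_{0,n}(X,d)$, for arbitrary $P$.
\end{enu}
\end{lem}

\begin{prop}\label{prop:limit}
Let $\sigma_1,\ldots,\sigma_n\in K_T(G/B)$, and let $\widetilde d$ lie over $d$. As $\widetilde d_j\to\infty$ for all $j\in I_P$,
\[
\langle\sigma_1,\ldots,\sigma_n\rangle_{\widetilde d}\longrightarrow\langle\pi_*\sigma_1,\ldots,\pi_*\sigma_n\rangle_d .
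\]
\end{prop}

\begin{proof}
Inserting the class $1$, we may assume that $n\ge3$. If $|I_P|=1$, the claim follows from Lemma~\ref{lem:lifts}\,(1), $(*)$ and flat base change.

In general, let $\pi_j$ be the projection for the minimal parabolic subgroup of $j\in I_P$. Taking the limit in $\widetilde d_j$ first, we see that the limit vanishes whenever some $\sigma_k$ lies in $\ker\pi_{j*}$. Now $\pi_*$ sends the class of a Schubert variety to the class of its image. So $\ker\pi_*$ is spanned by the differences $[\CO_{X_v}]-[\CO_{X_{vs_j}}]$ for $v\in W$ and $j\in I_P$, and equals $\sum_{j\in I_P}\ker\pi_{j*}$. We may therefore replace each $\sigma_k$ by $\pi^*\pi_*\sigma_k$. For such classes, the claim follows from Lemma~\ref{lem:lifts}\,(2) and $(*)$.
\end{proof}

\subsection{Finishing the proof of Theorem~\ref{thm:invariants}}

The map $\pi_*:K_T(G/B)\to K_T(G/P)$ is surjective, and pushforwards are compatible with composition. So it suffices to prove (3) for $\pi:G/B\to G/P$.

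For a series $F\in\prod_{i\in I}(1-Q_i)^{-1}R(T)[Q]$, put
\[
\Res F:=\Bigl(F\prod_{j\in I_P}(1-Q_j)\Bigr)\Big|_{Q_j=1,\ j\in I_P}.
\]
The coefficient of $Q^d$ in $\Res F$ is the limit of the coefficients of $Q^{\widetilde d}$ in $F$. By part (1) and Proposition~\ref{prop:limit},
\[
\Res\CG_t(\sigma_1,\ldots,\sigma_n)=\CG_{\pi_*t}(\pi_*\sigma_1,\ldots,\pi_*\sigma_n),
\]
where $\Res$ is applied to each Taylor coefficient in $t$. This identity remains valid when the $\sigma_k$ are polynomial in $Q$. By Theorem~\ref{thm:ring}\,(2), we may thus apply $\Res$ to \eqref{eq:product}, and we get
\[
\CG_{\pi_*t}(\pi_*(\sigma\star_t\tau),\pi_*\upsilon)=\CG_{\pi_*t}(\pi_*\sigma,\pi_*\tau,\pi_*\upsilon).
\]
The classes $\pi_*\upsilon$ exhaust $K_T(G/P)$, so (3) follows from the definition of the product on $G/P$.

For (2), lift the $\sigma_k$ to $G/B$ and apply Proposition~\ref{prop:limit} twice, for $P$ and for $G$. This shows that the limit of $\langle\sigma_1,\ldots,\sigma_n\rangle_d$, as all $d_i\to\infty$, is the corresponding invariant of a point, namely $\prod_k\chi(\sigma_k)$. By (1), the limit is attained in the stated range. \qed

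\begin{rem}
The ring $K(G/B)$ is generated by line bundles, so the reconstruction of \cite{IMT} recovers the big quantum $K$-ring of $G/B$ from its $q$-difference module at $t=0$. By Theorem~\ref{thm:invariants}\,(3), this one module determines the big quantum $K$-ring of every $G/P$, even when $K(G/P)$ is not generated by line bundles.
\end{rem}

\appendix
\section*{Appendices}

\section{Proof of Lemma~\ref{lem:bound}}\label{app:bound}

Let $\overline Y$ be the closure of a component of $Y$, of dimension $m$ and codimension $h=s-m$. Degrees are taken with respect to $L$.

Choose $h$ of the given sections that generate the ideal of $\overline Y$ at its generic point. Their Koszul complex maps to $\CO_{\overline Y}$. Dualizing into $\omega_\Sigma$ and taking the $h$-th cohomology sheaf, we get a map
\[
\omega_{\overline Y}=\mathcal{E}xt^h(\CO_{\overline Y},\omega_\Sigma)\longrightarrow(\omega_\Sigma\otimes L^{ah})|_{\overline Y}.
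\]
It is an isomorphism at the generic point. Since $\omega_{\overline Y}$ is torsion free, it is injective. As $\omega_\Sigma^{-1}$ is globally generated, $\omega_{\overline Y}$ embeds in $L^{ah}|_{\overline Y}$.

Let $\rho:\widetilde Y\to\overline Y$ be a log resolution of $(\overline Y,H\cap\overline Y)$, and $\Delta$ the reduced preimage of $H$. Then $\Delta\le\rho^*H$ and $\rho_*\omega_{\widetilde Y}\subset\omega_{\overline Y}$. Hence
\[
\pg(\overline Y\setminus H)\le\dim H^0(\overline Y,L^{ah+1}).
\]

A reduced projective scheme $F$ of pure dimension $m$ satisfies $\dim H^0(F,L^k)\le\binom{k+m}{m}\deg F$ for $k\ge0$. This is clear for $m=0$. For $m>0$, it follows by induction on $m$ and $k$ by restricting to a general hyperplane section, since $H^0(F,L^{-1})=0$. Therefore
\[
\pg(\overline Y\setminus H)\le2^{ah+1+m}\deg\overline Y\le2^{as+1}\deg\overline Y.
\]

Finally, the degrees of the irreducible components of $Z$ add up to at most $a^s(L^s)$. To see this, start from $\Sigma$, and at each of $s$ steps cut every component not contained in $Z$ with a general linear combination of the given sections. By B\'ezout's theorem, each step multiplies the total degree by at most $a$, and every component of $Z$ appears at the end. Summing over the components of $Y$ proves the lemma. \qed

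\section{Proof of Lemma~\ref{lem:lifts}}\label{app:lifts}

The source of each morphism is irreducible and proper. So, once the morphism is known to be dominant, it is surjective, and the maps with smooth domain are dense in its general fiber. It therefore suffices to study the lifts to $G/B$ of a general map $f:\BP^1\to X$ of degree $d$.

(1) Let $I_P=\{j\}$. Then $G/B=\BP(\mathcal V)$ for a bundle $\mathcal V$ of rank two on $X$, with tautological subbundle $\CO(-\vpi_j)$. The splitting type of $f^*\mathcal V$ is constant for general $f$. A lift of degree $\widetilde d$ is a line subbundle $\CO(-\widetilde d_j)\subset f^*\mathcal V$, and prescribing its fibers at $n$ points is a linear condition. For large $\widetilde d_j$, these lifts form a nonempty open subset of a projective space. This proves (1).

(2) Every $f$ has a lift, and there are countably many degrees. So the morphism is dominant for one degree $\widetilde d^{\,0}$ over $d$. Attaching chains of lines in a fiber of $\pi$ shows that it is dominant for every $\widetilde d\ge\widetilde d^{\,0}$ over $d$.

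Let $L_P$ be the Levi quotient of $P$, with Borel subgroup $B_P$, and let $\mathcal F$ be the $L_P$-bundle on $\BP^1$ induced by $f$. We claim that $\mathcal F$ is rigid for general $f$. Write $\mathfrak g,\mathfrak p,\mathfrak l$ for the bundles on $\BP^1$ associated with the Lie algebras of $G,P,L_P$. The Kodaira--Spencer map is the composite
\[
H^0(\mathfrak g/\mathfrak p)\to H^1(\mathfrak p)\to H^1(\mathfrak l).
\]
It is surjective, because $\mathfrak g$ is trivial and $\BP^1$ is a curve. On the other hand, there are only countably many $L_P$-bundles on $\BP^1$. So the isomorphism class of $\mathcal F$ is constant on a dense open set of maps, and the Kodaira--Spencer map vanishes at a general point. Thus $H^1(\mathfrak l)=0$, as claimed.

The bundle $\mathcal F$ is induced by a cocharacter of $T$. So $\Aut\mathcal F$ is an extension of the centralizer of this cocharacter by a unipotent group, and is a connected linear algebraic group.

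The lifts of $f$ of degree $\widetilde d$ are the reductions of $\mathcal F$ to $B_P$ of that degree. All $B_P$-bundles of that degree occur in one family parametrized by an affine space $\BA$. Indeed, such a bundle is given by a transition function over $\BC^*$ with fixed torus part. By induction on the height, its component in each root subgroup can be taken from a finite-dimensional space of Laurent polynomials representing $H^1$ of the corresponding line bundle.

By rigidity, the locus $\BA^\circ\subset\BA$ where the induced $L_P$-bundle is isomorphic to $\mathcal F$ is open. The pairs consisting of a point of $\BA^\circ$ and such an isomorphism form an $\Aut\mathcal F$-torsor over $\BA^\circ$. Its base and fibers are irreducible and rational, so it is irreducible and rationally connected \cite{GHS}. It maps onto the space of lifts, which is therefore irreducible and rationally connected as well. This proves (2). \qed

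\begin{thebibliography}{BCMP3}
\bibitem[ACT]{ACT} D.~Anderson, L.~Chen, and H.-H.~Tseng, On the finiteness of quantum $K$-theory of a homogeneous space (with an appendix by H.~Iritani), \textit{Int. Math. Res. Not.} \textbf{2022}, no.~2, 1313--1349.
\bibitem[AGM]{AGM} D.~Anderson, S.~Griffeth, and E.~Miller, Positivity and Kleiman transversality in equivariant $K$-theory of homogeneous spaces, \textit{J. Eur. Math. Soc.} \textbf{13} (2011), 57--84.
\bibitem[Br1]{Br1} M.~Brion, Positivity in the Grothendieck group of complex flag varieties, \textit{J. Algebra} \textbf{258} (2002), 137--159.
\bibitem[Br2]{Br2} M.~Brion, Lectures on the geometry of flag varieties, in \textit{Topics in Cohomological Studies of Algebraic Varieties}, Birkh\"auser, 2005, 33--85.
\bibitem[BCMP1]{BCMP1} A.~Buch, P.-E.~Chaput, L.~Mihalcea, and N.~Perrin, Finiteness of cominuscule quantum $K$-theory, \textit{Ann. Sci. \'Ec. Norm. Sup\'er.} \textbf{46} (2013), 477--494.
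\bibitem[BCMP2]{BCMP2} A.~Buch, P.-E.~Chaput, L.~Mihalcea, and N.~Perrin, A Chevalley formula for the equivariant quantum $K$-theory of cominuscule varieties, \textit{Algebr. Geom.} \textbf{5} (2018), 568--595.
\bibitem[BCMP3]{BCMP3} A.~Buch, P.-E.~Chaput, L.~Mihalcea, and N.~Perrin, Positivity of minuscule quantum $K$-theory, arXiv:2205.08630.
\bibitem[BM]{BM} A.~Buch and L.~Mihalcea, Quantum $K$-theory of Grassmannians, \textit{Duke Math. J.} \textbf{156} (2011), 501--538.
\bibitem[FGLX]{FGLX} N.~Fan, P.~Guo, C.~Li, and R.~Xiong, Schubert calculus in the eye of the storm, arXiv:2611.25956.
\bibitem[FP]{FP} W.~Fulton and R.~Pandharipande, Notes on stable maps and quantum cohomology, in \textit{Algebraic Geometry, Santa Cruz 1995}, Proc. Sympos. Pure Math. \textbf{62}, Part~2, 1997, 45--96.
\bibitem[Giv1]{Giv1} A.~Givental, Equivariant Gromov--Witten invariants, \textit{Int. Math. Res. Not.} \textbf{1996}, no.~13, 613--663.
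\bibitem[Giv2]{Giv2} A.~Givental, On the WDVV equation in quantum $K$-theory, \textit{Michigan Math. J.} \textbf{48} (2000), 295--304.
\bibitem[GHS]{GHS} T.~Graber, J.~Harris, and J.~Starr, Families of rationally connected varieties, \textit{J. Amer. Math. Soc.} \textbf{16} (2003), 57--67.
\bibitem[Iit]{Iit} S.~Iitaka, \textit{Algebraic Geometry}, Grad. Texts in Math. \textbf{76}, Springer, 1982.
\bibitem[IMT]{IMT} H.~Iritani, T.~Milanov, and V.~Tonita, Reconstruction and convergence in quantum $K$-theory via difference equation, \textit{Int. Math. Res. Not.} \textbf{2015}, no.~11, 2887--2937.
\bibitem[Kat1]{Kat1} S.~Kato, Loop structure on equivariant $K$-theory of semi-infinite flag manifolds, \textit{Ann. of Math.} \textbf{202} (2025); arXiv:1805.01718.
\bibitem[Kat2]{Kat2} S.~Kato, On quantum $K$-groups of partial flag manifolds, arXiv:1906.09343.
\bibitem[KP]{KP} B.~Kim and R.~Pandharipande, The connectedness of the moduli space of maps to homogeneous spaces, in \textit{Symplectic Geometry and Mirror Symmetry}, World Scientific, 2001, 187--201.
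\bibitem[KM]{KM} J.~Koll\'ar and S.~Mori, \textit{Birational Geometry of Algebraic Varieties}, Cambridge Univ. Press, 1998.
\bibitem[KN]{KN} T.~Kouno and S.~Naito, Borel-type presentation of the torus-equivariant quantum $K$-ring of flag manifolds of type $C$, \textit{Forum Math. Sigma} \textbf{13} (2025), e198.
\bibitem[Lee]{Lee} Y.-P.~Lee, Quantum $K$-theory, I: Foundations, \textit{Duke Math. J.} \textbf{121} (2004), 389--424.
\bibitem[LM]{LM} C.~Lenart and T.~Maeno, Quantum Grothendieck polynomials, arXiv:math/0608232.
\bibitem[LL]{LL} N.~C.~Leung and C.~Li, Classical aspects of quantum cohomology of generalized flag varieties, \textit{Int. Math. Res. Not.} \textbf{2012}, no.~16, 3706--3722.
\bibitem[LLYZ]{LLYZ} C.~Li, Z.~Liu, T.~Y.~Yu, and C.~Zhang, Convergence and semisimplicity of big quantum cohomology of flag varieties, arXiv:2610.28418.
\bibitem[MNS]{MNS} T.~Maeno, S.~Naito, and D.~Sagaki, A presentation of the torus-equivariant quantum $K$-theory ring of flag manifolds of type $A$, Part I: the defining ideal, \textit{J. Lond. Math. Soc.} \textbf{111} (2025); arXiv:2302.09485.
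\end{thebibliography}
\end{document}
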